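# The mass gap of the XYZ chain and the free energy of the eight-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic spin-½ XYZ chain of even length is gapped at all non-critical couplings. The gap converges to the value predicted by Johnson, Krinsky and McCoy in 1973, including in the regime with bound states. We also prove Baxter's formula for the free energy of the eight-vertex model. The starting point is the discrete inversion identity from separation of variables. We turn it into an operator-norm estimate, which controls all $2^N$ eigenvalues without any completeness or string hypothesis.

## 1. Introduction

Consider the Hamiltonian
$$H_N=\sum_{j\in\mathbb Z/N}\left(J_z\sigma^z_j\sigma^z_{j+1}-J_x\sigma^x_j\sigma^x_{j+1}-J_y\sigma^y_j\sigma^y_{j+1}\right).$$
For even $N$, spin rotations reduce arbitrary real couplings to $J_z\ge J_x\ge|J_y|$. The case $J_z=J_x$ is the critical XXZ chain. The case $J_y=-J_x$ is the XXZ ferromagnet, whose gap is known [KN]. We treat all remaining cases:
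$$J_z>J_x\ge J_y>-J_x .$$

**The predictions.** Baxter computed the ground state energy, the eight-vertex free energy [B1] and the interfacial tension [B3]. The gap was computed in [dCG] for $J_x=J_y$ and in [JKM] in general. These calculations make assumptions about the Bethe roots and about which solutions give the lowest states. The inversion relation method [S, KZ] assumes analyticity properties instead, and [XCYW] relies on observed patterns of zeros. To prove a gap one must exclude every other eigenvalue. Even selecting the physical solutions of the XYZ Bethe equations is the subject of a recent conjecture [JLMT].

**The best rigorous results.** To my knowledge they are the following.

- The free-fermion case $J_y=0$ is solved [LSM, FW]. There are perturbative results near it [BM, BFM] and near the Ising limit [BKU, DK].
- For the XXZ chain and the six-vertex model, the ground state energy and free energy are proved [YY, K, D2]. Néel order is proved throughout the massive regime [ADW].
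- For the massive six-vertex model, [D1] computes ratios of the *top* eigenvalues of different magnetization sectors. This does not bound the other eigenvalues in the sector of the ground state. Even the identification of the subdominant state is recorded as unproved in [DA, §1.5.3].

**What is new.** Theorems 1 and 2 prove the predicted gap and free energy at all the couplings above. Theorem 3 gives the inversion relation in operator norm and a particle description of the entire spectrum, with exact multiplicities. Inversion relations had been obtained in the normalized Hilbert–Schmidt norm [IMP], which does not see the lowest states. We do not treat order parameters or correlation functions.

**Method.** Niccoli [N, §3.3] constrains the eigenvalues of the inhomogeneous eight-vertex transfer matrix by two facts. They are quasi-periodic, and they satisfy an inversion identity exactly at the $N$ inhomogeneities. He uses this to study finite chains. In the homogeneous limit, the identity says that the error in the inversion relation has a zero of order $N$. We show that this error has norm at most $5$ on the boundary of an annulus. The Schwarz lemma then makes it exponentially small inside.

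## 2. Results

### Parameters

Put
$$\omega_x=\sqrt{J_z^2-J_x^2},\qquad \omega_y=\sqrt{J_z^2-J_y^2},\qquad J=\omega_x+\omega_y,\qquad k=\frac{\omega_y-\omega_x}{J}\in[0,1).$$
Let $k'=\sqrt{1-k^2}$, and let $K,K'$ be the complete elliptic integrals of $k,k'$. Define $\hat\lambda\in(0,K')$ by the first equation below. The other two follow from it:
$$J_x+J_y=J\operatorname{cs}\hat\lambda,\qquad J_x-J_y=Jk\operatorname{sc}\hat\lambda,\qquad 2J_z=\frac{J\operatorname{dn}\hat\lambda}{\operatorname{sn}\hat\lambda\operatorname{cn}\hat\lambda}\qquad(\text{modulus }k').\tag{1}$$
Set
$$\lambda=\frac{\pi\hat\lambda}{2K},\qquad \tau=\frac{\pi K'}{2K},\qquad q=e^{-2\tau},\qquad \ell=\min(\lambda,\tau-\lambda).$$
Then $0<\lambda<\tau\le\infty$, and $\ell=\lambda$ exactly when $J_y\ge0$. We rescale $H_N$ so that $J=2K/\pi$. To undo the rescaling, multiply energies by $\pi J/2K$.

### The transfer matrix

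Let
$$\vartheta_1(u)=2\sinh u\prod_{n\ge1}(1-q^{2n}e^{2u})(1-q^{2n}e^{-2u}),\qquad \vartheta_4(u)=\prod_{n\ge1}(1-q^{2n-1}e^{2u})(1-q^{2n-1}e^{-2u}),$$
and put $h=\vartheta_1\vartheta_4$ and $\varphi(u)=h(\lambda-u)h(\lambda+u)$. The eight-vertex matrix is
$$R(u)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix},\qquad
\begin{aligned}\vartheta_4(0)\,a&=\vartheta_4(\lambda)\vartheta_1(\lambda-u)\vartheta_4(u),\\ \vartheta_4(0)\,b&=\vartheta_4(\lambda)\vartheta_4(\lambda-u)\vartheta_1(u),\\ \vartheta_4(0)\,c&=\vartheta_1(\lambda)\vartheta_4(\lambda-u)\vartheta_4(u),\\ \vartheta_4(0)\,d&=q^{1/2}\vartheta_1(\lambda)\vartheta_1(\lambda-u)\vartheta_1(u).\end{aligned}$$
Up to a common factor, $0<u<\lambda<\tau\le\infty$ parametrizes the principal regime $a,b>0$, $d\ge0$, $c>a+b+d$ [B4, Ch. 10].

The transfer matrix is $T(u)=\operatorname{tr}_0R_{0N}(u)\cdots R_{01}(u)$. The partition function on the torus is $Z_{N,M}=\operatorname{tr}T(u)^M$. Baxter's function $\kappa$ is defined for $-\ell<\operatorname{Re}u<\lambda+\ell$ by
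$$\log\kappa(u)=\lambda-\sum_{m\ge1}\frac{\cosh m(\tau-2\lambda)}{\sinh m\tau}\,\frac{\cosh m(\lambda-2u)}{m\cosh m\lambda}.$$
For $\tau=\infty$ the first fraction means $e^{-2m\lambda}$. Put
$$e_0=-\frac{\kappa'(0)}{\kappa(0)}-\frac{h'(\lambda)}{2h(\lambda)}.$$

### One-particle functions

For $w>0$ and $0<\operatorname{Re}z<\lambda$, let
$$B_w(u)=\prod_{p\in\mathbb Z}\left|\tan\frac{\pi(u+ip\pi)}{2w}\right|,\qquad
\varepsilon(z)=\operatorname{Re}\sum_{p\in\mathbb Z}\frac{\pi/\lambda}{\sin(\pi(z+ip\pi)/\lambda)}=\operatorname{Re}\sum_{m\in\mathbb Z}\frac{e^{m(2z-\lambda)}}{\cosh m\lambda}.$$
The last equality is Poisson summation. The function $\varepsilon$ is the derivative of $\log B_\lambda$ in the real direction. Write $z^*=\lambda-\bar z$, and set
$$z_0=\frac{\ell+i\pi}{2},\qquad \gamma(u)=B_\lambda(u-z_0)B_\lambda(u-z_0^*),\qquad \beta=B_\lambda(i\pi/2).$$

Below, $C$ and $\eta$ denote positive constants that depend only on $\lambda$ and $\tau$.

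**Theorem 1 (mass gap).** *Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H_N$. As $N\to\infty$ through even integers, $E_1$ and $E_2$ equal $Ne_0+O(e^{-\eta N})$, and*
$$E_3-E_1\longrightarrow\Delta:=2\varepsilon(z_0)=2\sum_{m\in\mathbb Z}(-1)^m\frac{\cosh m(\lambda-\ell)}{\cosh m\lambda}>0 .$$

Positivity follows from the first series for $\varepsilon$, which gives
$$\Delta=\frac{4\pi}{\lambda}\sum_{p\ge0}\frac{\sin\zeta\,\cosh x_p}{\sin^2\zeta+\sinh^2x_p},\qquad \zeta=\frac{\pi\ell}{2\lambda},\quad x_p=\frac{(2p+1)\pi^2}{2\lambda}.\tag{2}$$
For example, the XXZ antiferromagnet with $J_x=J_y=1$ and $J_z=\cosh\lambda$ has gap $4\sinh\lambda\sum_{m\in\mathbb Z}(-1)^m/\cosh m\lambda$ for every $\lambda>0$.

**Corollary (critical exponent).** *Fix $J_x>0$ and $J_y=J_x\cos\mu$, with $0<\mu<\pi$. As $J_z\downarrow J_x$, the gap of the unrescaled chain lies between two positive multiples of $(J_z-J_x)^{\pi/(2\mu)}$.*

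**Theorem 2 (eight-vertex model).** *Fix $0<u<\lambda$, and order the eigenvalues of $T(u)$ so that $|\Lambda_1|\ge|\Lambda_2|\ge\cdots$. Let $M,N\to\infty$ through even integers.*

1. *$(MN)^{-1}\log Z_{N,M}\to\log\kappa(u)$.*
2. *The two leading eigenvalues are $\pm\kappa(u)^N(1+O(e^{-\eta N}))$, and $|\Lambda_3/\Lambda_1|\to\gamma(u)<1$.*
3. *If $u=\lambda/2$, that is $a=b$, then $N^{-1}\log(1-|\Lambda_2/\Lambda_1|)\to\log\beta$.*

Part 3 is Baxter's interfacial tension. The symmetries of $Z_{N,M}$ [FW; B4, Ch. 10] map generic positive weights into the principal regime. By continuity, part 1 therefore gives the free energy for all positive weights.

The matrices $T(u)$ and $H_N$ have a common orthonormal eigenbasis (§3). We call its elements *states*. A state has an energy $E$ and an entire eigenvalue function $\Lambda(u)$. Let $z_1,\dots,z_n$ be the zeros of $\Lambda$ in $0<\operatorname{Re}u<\lambda$, taken modulo $i\pi$ and with multiplicity.

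**Theorem 3 (the whole spectrum).** *Here $N$ may be even or odd.*

1. *For every $N$ and $|\operatorname{Re}u|\le\ell/2$,*
$$\left\|\varphi(u)^{-N}T(u)T(u+\lambda)-1\right\|\le5B_\ell(u)^N .$$
2. *Suppose $5(1-\operatorname{sech}(\pi^2/2\ell))^{N/2}<1$. Then every state has $n\equiv N\pmod 2$, and each such value of $n$ is taken by exactly $2\binom Nn$ states.*
3. *For large $N$, the zeros of every state satisfy $\ell/2-C/N\le\operatorname{Re}z_j\le\lambda-\ell/2+C/N$. Uniformly over all states and $0\le\operatorname{Re}u\le\lambda$,*
$$|\Lambda(u)|=|\kappa(u)|^N\left(1+O(e^{-\eta N})\right)\prod_{j=1}^nB_\lambda(u-z_j),\qquad E=Ne_0+\sum_{j=1}^n\varepsilon(z_j)+O(e^{-\eta N}).\tag{3}$$

Sections 3 and 4 prove Theorem 3, the free energy formula and the lower bound on the gap. Sections 5 and 6 show that the bound is attained.

## 3. The inversion relation in operator norm

### Standard identities

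Let $P$ exchange the two tensor factors, and let $\check R=PR$. The matrix $R$ commutes with $P$ and with each $\sigma^\alpha\otimes\sigma^\alpha$, and its two partial transposes agree. We use the following properties [B4, Ch. 10]:
$$\check R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{13}(v)R_{23}(u)\check R_{12}(u-v),\tag{4}$$
$$\check R(0)=h(\lambda),\qquad R(u)R(-u)=\varphi(u),\qquad R(u)^\dagger=R(\bar u),\tag{5}$$
$$R(\lambda-u)=\sigma_1^xR(u)^{t_1}\sigma_1^x.\tag{6}$$
The product formulas give $R(u+i\pi)=-\sigma^z_1R(u)\sigma_1^z$. For $\tau<\infty$ they also give
$$\vartheta_1(u+\tau)=e^{u+\tau}\vartheta_4(u),\qquad\vartheta_4(u+\tau)=-e^u\vartheta_1(u),\tag{7}$$
and hence $R(u+\tau)=e^{\tau-\lambda+2u}\sigma^y_1R(u)\sigma^y_1$.

It follows that the $T(u)$ commute with each other, with $S=\prod\sigma_j^z$ and with $F=\prod\sigma^x_j$. Moreover,
$$T(u)^\dagger=T(\lambda-\bar u),\qquad T(u+i\pi)=(-1)^NT(u),\qquad T(u+\tau)=e^{N(\tau-\lambda+2u)}T(u).\tag{8}$$
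So the $T(u)$ are normal and can be diagonalized together with $S$. The zeros of each $\Lambda$ are invariant under $z\mapsto z^*$.

We have $T(0)=h(\lambda)^NU$, where $U$ is the cyclic shift, and $T(0)^{-1}T'(0)=\sum_j\check R'_{j,j+1}(0)/h(\lambda)$. Using (1) and $q^{1/4}\vartheta_1(u)/\vartheta_4(u)=\sqrt k\operatorname{sc}(2Ku/\pi,k')$, this becomes
$$H_N=-T(0)^{-1}T'(0)-\frac{Nh'(\lambda)}{2h(\lambda)}.\tag{9}$$

Finally, $\log h(w)=w-\sum_{m\ge1}\cosh m(\tau-2w)/(m\sinh m\tau)$ for $0<\operatorname{Re}w<\tau$. Comparing series gives
$$\kappa(\lambda-u)=\kappa(u),\qquad\kappa(0)=h(\lambda),\qquad\kappa(u)\kappa(u+\lambda)=\varphi(u)\quad(|\operatorname{Re}u|<\ell).\tag{10}$$

### Two lemmas

Set
$$Y(u)=\varphi(u)^{-N}T(u)T(u+\lambda)-1 .$$
This function is $i\pi$-periodic and holomorphic in $|\operatorname{Re}u|<\ell$. By (8), $Y(u)^\dagger=Y(-\bar u)$.

**Lemma 1.** *$Y$ vanishes to order at least $N$ at $u=0$.*

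*Proof.* Take distinct imaginary numbers $\xi_1,\dots,\xi_N$, and let $T_\xi(u)=\operatorname{tr}_0R_{0N}(u-\xi_N)\cdots R_{01}(u-\xi_1)$. By (5) and (6), $T_\xi(\xi_j+\lambda)=T_\xi(\xi_j)^\dagger$.

Since $R(0)=h(\lambda)P$, the matrix $T_\xi(\xi_j)$ is $h(\lambda)$ times an ordered product of the matrices $R_{jm}(\xi_j-\xi_m)$, $m\ne j$. So (5) gives the identity of [N]:
$$T_\xi(\xi_j)T_\xi(\xi_j+\lambda)=\prod_{m=1}^N\varphi(\xi_j-\xi_m).$$
Thus the entire function $T_\xi(u)T_\xi(u+\lambda)-\prod_m\varphi(u-\xi_m)$ vanishes at $\xi_1,\dots,\xi_N$. Let all $\xi_j\to0$. ∎

**Lemma 2.** *For real $w,x$ with $|w|\le\ell$,*
$$\|T(w/2+ix)\,T(-w/2+ix)\|\le4\,|\varphi(w/2+ix)|^N .$$

*Proof.* By continuity we may assume $|w|<\ell$. On this interval $\check R(w)$ is real symmetric, and it is invertible by (5). Since $\check R(0)>0$, the matrix $G=\check R_{12}(w)$ is positive definite.

Put $u=w/2+ix$ and $v=u-w=-\bar u$. Let $1,2$ label two auxiliary spaces, and for a site $j$ let $L_j=R_{1j}(u)R_{2j}(v)$. Then $L_j^\dagger=R_{2j}(-u)R_{1j}(-v)$. By (4) and (5),
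$$L_j^\dagger GL_j=R_{2j}(-u)R_{1j}(-v)R_{1j}(v)R_{2j}(u)\,G=\varphi(u)\varphi(v)\,G=|\varphi(u)|^2G.$$
So $G^{1/2}L_jG^{-1/2}$ is $|\varphi(u)|$ times a unitary. Conjugation by $G^{1/2}$ does not change the partial trace $T(u)T(v)=\operatorname{tr}_{12}L_N\cdots L_1$. The partial trace of a unitary over a four-dimensional space has norm at most $4$. ∎

### Proof of Theorem 3(1)

The function $B_w$ is $i\pi$-periodic and satisfies
$$B_w(-u)=B_w(\bar u)=B_w(u)=1/B_w(u+w).$$
Locally it is the modulus of a meromorphic function. In $|\operatorname{Re}u|<w$ that function has no pole, and its only zero modulo $i\pi$ is a simple zero at $0$. From
$$\left|\tan\frac{\pi(s+ix)}{2w}\right|^2=\frac{\cosh(\pi x/w)-\cos(\pi s/w)}{\cosh(\pi x/w)+\cos(\pi s/w)}$$
we see that $B_w=1$ on $\operatorname{Re}u=\pm w/2$. Keeping only one factor, whose argument has imaginary part at most $\pi/2$ in modulus, gives
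$$B_w(s+ix)^2\le1-\cos(\pi s/w)\operatorname{sech}(\pi^2/2w)\qquad(|s|\le w/2).\tag{11}$$

If $\ell=\lambda$, Lemma 2 with $w=-\lambda$ gives $\|1+Y\|\le4$ on $\operatorname{Re}u=-\ell/2$.

If $\ell=\tau-\lambda$, then (8) gives $T(u+\lambda)=e^{N(2u-\ell)}T(u-\ell)$. So Lemma 2 with $w=\ell$ gives $\|1+Y\|\le4$ on $\operatorname{Re}u=\ell/2$.

In both cases $Y(u)^\dagger=Y(-\bar u)$ shows that $\|Y\|\le5$ on both lines $\operatorname{Re}u=\pm\ell/2$. Let $f$ be a matrix element of $Y$ between unit vectors. By Lemma 1, $\log|f|-N\log B_\ell$ is subharmonic on the annulus $\{|\operatorname{Re}u|\le\ell/2\}/i\pi\mathbb Z$. It is at most $\log5$ on the boundary, hence everywhere. ∎

## 4. The whole spectrum

### Proof of Theorem 3(2)

By (11) and the hypothesis, $\|Y(ix)\|<1$ for real $x$. So $T$ is invertible on $\operatorname{Re}u=0$ and on $\operatorname{Re}u=\lambda$. Define
$$\mathcal N=-\frac1\pi\int_0^\pi T(ix)^{-1}T'(ix)\,dx .$$
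Since $\Lambda(\lambda+ix)=\overline{\Lambda(ix)}$, the two boundary circles contribute equally to the argument principle. Hence $\mathcal N$ acts on a state as multiplication by $n$.

Keep $N$ fixed. First decrease $q$ to $0$ at fixed $\lambda$, and then let $\lambda\to\infty$. Along this path $\ell$ does not decrease, so the hypothesis stays true. Thus $\mathcal N$ is a continuous family of Hermitian matrices with integer spectrum, commuting with $U$ and $S$. Its multiplicities in each joint eigenspace of $U$ and $S$ are therefore constant.

At the end of the path, $\check R(u)/h(\lambda)\to\operatorname{diag}(e^{-u},1,1,e^{-u})$ locally uniformly in $u$. Hence
$$h(\lambda)^{-N}T(u)\to Ue^{-u\mathcal N_\infty},\qquad\mathcal N\to\mathcal N_\infty:=\sum_j\tfrac12(1+\sigma_j^z\sigma_{j+1}^z).$$
The operator $\mathcal N_\infty$ counts pairs of parallel neighbours, and it has the stated multiplicities. ∎

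### Proof of Theorem 3(3)

Fix a state, put $t=\Lambda/\kappa^N$, and write $Y$ also for the eigenvalue of $Y$. By (10),
$$t(u)\,t(u+\lambda)=1+Y(u).$$
By part 1 and (11), $|Y|<1$ for $|\operatorname{Re}u|\le\ell/2-C/N$. So $t$ has no zeros there. The symmetry $z\mapsto z^*$ gives the other bound on the zeros.

The function
$$\psi(u)=\log|t(u)|-\sum_j\log B_\lambda(u-z_j)$$
is harmonic on the closed strip $0\le\operatorname{Re}u\le\lambda$. On its boundary, $B_\lambda(u-z)B_\lambda(u-z^*)=1$. Since the zeros are symmetric, the sum vanishes there. Also $t(\lambda+ix)=\overline{t(ix)}$. So on both boundary lines $\psi$ equals $\frac12\log(1+Y(ix))$.

The function $\frac12\log(1+Y)$ is holomorphic and $O(e^{-\eta N})$ on $|\operatorname{Re}u|\le\ell/4$. Its Fourier coefficients therefore satisfy $|f_m|\le Ce^{-\eta N-|m|\ell/2}$. Since
$$\psi(s+ix)=\sum_{m\in\mathbb Z}f_m\,e^{2imx}\,\frac{\cosh m(\lambda-2s)}{\cosh m\lambda},$$
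both $\psi$ and $\partial_s\psi$ are $O(e^{-\eta N})$, uniformly in the state. This proves the first formula in (3). By (9), the real number $E$ equals $Ne_0-\partial_s\log|t(s)|$ at $s=0$. This gives the second formula. ∎

### Three special states

Complex conjugation of an eigenvector replaces $\Lambda(u)$ by $\overline{\Lambda(\bar u)}$ and preserves $n$. So if $U=\pm1$ and the values of $(n,U,S)$ single out one state, then its $\Lambda$ is real on the real axis. We can read these multiplicities from $\mathcal N_\infty$.

*Even $N$.* The two states with $n=0$ have $U=1$ and $U=-1$. Their functions $t_\pm$ are real and nonzero on $[0,\lambda]$, and $t_\pm(0)=\pm1$. By (3),
$$t_\pm(u)=\pm1+O(e^{-\eta N})\quad(0\le u\le\lambda),\qquad E_\pm=Ne_0+O(e^{-\eta N}).\tag{12}$$

*Odd $N$.* Exactly one state has $n=1$ and $U=S=1$. Its zero is fixed, modulo $i\pi$, by $z\mapsto z^*$ and by $z\mapsto\bar z$. So it is $\lambda/2$ or $(\lambda+i\pi)/2$. Since $\Lambda(0)=\Lambda(\lambda)>0$, a single simple real zero is impossible. Hence this state has
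$$|t(\lambda/2)|=\beta+O(e^{-\eta N}).\tag{13}$$

### The cost of a zero

For real $u\in(0,\lambda)$ put
$$\mathcal G(u,z)=-\log\left[B_\lambda(u-z)B_\lambda(u-z^*)\right]=-\log B_\lambda(z-u)-\log B_\lambda(z-\lambda+u).$$

**Lemma 3.** *For $0<\operatorname{Re}z<\lambda$, the function $\mathcal G(u,z)$ is positive, and it is strictly decreasing in $\operatorname{Im}z\in[0,\pi/2]$. For $0<s\le\lambda/2$, both $\mathcal G(u,\cdot)$ and $\varepsilon$ attain their minimum over $s\le\operatorname{Re}z\le\lambda-s$ at $z=s+i\pi/2$.*

*Proof.* As a function of $z$, $\mathcal G$ vanishes on $\operatorname{Re}z\in\{0,\lambda\}$. It is harmonic in between, apart from positive logarithmic poles at $u$ and $\lambda-u$. So it is superharmonic and positive.

It is also even and $\pi$-periodic in $\theta=\operatorname{Im}z$. Hence $\partial_\theta\mathcal G$ is harmonic in the rectangle $(0,\lambda)\times(0,\pi/2)$ and vanishes on the boundary away from the poles. Near a pole $u'$ it is a positive multiple of $-\theta/|z-u'|^2$, plus $O(\theta)$. By the maximum principle, $\partial_\theta\mathcal G<0$ in the rectangle.

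The minimum principle and the symmetry $z\mapsto z^*$ now locate the minimum of $\mathcal G$. The claim for $\varepsilon$ follows from $2\varepsilon(z)=\lim_{u\downarrow0}\mathcal G(u,z)/u$. ∎

In particular $\gamma(u)<1$. Also $B_\lambda(i\theta)\le\beta<1$, with equality only for $\theta\equiv\pi/2 \pmod\pi$.

The zeros are symmetric, so $\sum_j\log B_\lambda(u-z_j)=-\frac12\sum_j\mathcal G(u,z_j)$. Apply Lemma 3 with $s=\ell/2-C/N$. By (3), uniformly over all states with $n\ge1$,
$$|t(u)|\le(\gamma(u)+o(1))^{n/2},\qquad E-Ne_0\ge n\left(\Delta/2-o(1)\right).\tag{14}$$
Together with (12), this proves the statements on the two leading eigenvalues in Theorems 1 and 2. It also gives, for even $N$,
$$\liminf\,(E_3-E_1)\ge\Delta,\qquad\limsup|\Lambda_3/\Lambda_1|\le\gamma(u).\tag{15}$$

### Proof of Theorem 2(1)

Since $R_{12}=R_{21}$, we have $Z_{N,M}=Z_{M,N}$. So we may assume $M\ge N$. In the sum $\kappa^{-MN}Z_{N,M}=\sum t^M$, the two states (12) contribute a positive amount $e^{o(M)}$. The other states contribute at most $\sum_{n\ge2}2N^n(\gamma(u)+o(1))^{nM/2}$ in modulus, which is exponentially small in $M$. ∎

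By (3), equality in (15) follows from the next statement.

**Proposition 4.** *For each large even $N$ there is a state with $n=2$, such that its zeros tend to $z_0$ and $z_0^*$ as $N\to\infty$.*

## 5. The splitting, and Proposition 4 for $J_y\ge0$

We compute one partition function in both lattice directions. The idea that finite-size corrections encode particle masses goes back to Lüscher [L].

Take $u=\lambda/2$, so that $T$ is Hermitian. Write $\gamma=\gamma(\lambda/2)$ and $\mathcal Z(L,M)=\kappa^{-LM}Z_{L,M}$. Let $M\to\infty$ through even integers, and let $L\ge M^2$. On the ring of length $M$, write $t_\pm=\pm e^{\delta_\pm}$. Then $\delta_\pm=O(e^{-\eta M})$ by (12).

The other states of that ring contribute at most $2^M\gamma^{L/2}$ to $\mathcal Z$, by (14). Hence
$$\mathcal Z(L,M)=e^{L\delta_+}+(-1)^Le^{L\delta_-}+O(\beta^{4M}).\tag{16}$$
On the other hand, $\mathcal Z(L,M)$ is the sum of the nonnegative numbers $t^M$ over the states of the ring of length $L$.

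### Proof of Theorem 2(3)

Take $L=M^2+1$. Every state of this ring has odd $n$, so it has a zero on $\operatorname{Re}z=\lambda/2$. Treating the remaining zeros as in (14), we get
$$|t|\le(\beta+o(1))(\gamma+o(1))^{(n-1)/2}.$$
There are at most $2L^n$ states for each $n$, and (13) supplies a matching lower bound. So $\mathcal Z(L,M)=\beta^Me^{o(M)}$. Since $L\delta_\pm\to0$, (16) gives
$$\delta:=\tfrac12(\delta_+-\delta_-)=\beta^Me^{o(M)}.\tag{17}$$
This proves Theorem 2(3), for either sign of $J_y$. ∎

### Proof of Proposition 4 when $\ell=\lambda$

Now $\gamma=\beta^2$. Let $L\ge M^2$ be even, with $L\beta^{M/2}$ bounded. Let $\Sigma(L)$ be the sum of $t^M$ over the $L(L-1)$ states with $n=2$ on the ring of length $L$. Put $\bar\delta=(\delta_++\delta_-)/2$. Comparing (16) with (12) and (14) gives
$$2e^{L\bar\delta}\cosh(L\delta)-2=\Sigma(L)+O\!\left(L^4\beta^{4M}e^{o(M)}\right).\tag{18}$$

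First take $L=M^2$. By (14) and (17), both $\Sigma(L)$ and $\cosh(L\delta)-1$ are at most $\beta^{2M}e^{o(M)}$. Therefore
$$|\bar\delta|\le\beta^{2M}e^{o(M)}.$$

Now let $N$ be large and even, and let $M$ be the largest even integer with $\beta^{-M/2}\le N$. Apply (18) with $L=N$. We have
$$N^2\delta^2=\beta^Me^{o(M)},\qquad N|\bar\delta|\le\beta^{3M/2}e^{o(M)},\qquad N^4\beta^{4M}=O(\beta^{2M}).$$
So $\Sigma(N)=\beta^Me^{o(M)}$. This sum has fewer than $N^2=O(\beta^{-M})$ terms. Hence some state with $n=2$ has $|t(\lambda/2)|\ge\beta^2-o(1)$.

Its two zeros lie within $C/N$ of the line $\operatorname{Re}z=\lambda/2$. So each factor $B_\lambda(\lambda/2-z_j)$ in (3) is at most $\beta+o(1)$, and both factors must tend to $\beta$. By Lemma 3, both zeros tend to $(\lambda+i\pi)/2=z_0=z_0^*$. ∎

## 6. Proposition 4 for $J_y<0$

Here $\ell<\lambda$ and $\tau=\lambda+\ell$, and the lowest excitation is a bound state. We obtain it as a Perron vector. We locate its zeros using Baxter's product vectors [B2] and a continuity argument in the spirit of [YY].

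Call the given value of $\lambda$ by the name $\lambda_0$. Keep $\ell$ fixed and let $\lambda$ vary in $[\lambda_0,\infty)$. Let $N$ be even and large, and put
$$r=N/2-1,\qquad\chi=(-1)^r,\qquad u=\lambda/2+v .$$

### Step 1. The state

Let $V$ be spanned by the configurations whose number of up spins is congruent to $r$ modulo $2$. All four weights are positive at $u=\lambda/2$, so $T(\lambda/2)|_V$ has strictly positive entries. Let $\Omega$ be its positive unit Perron vector.

By simplicity, $\Omega$ is continuous in $\lambda$, satisfies $F\Omega=\Omega$, and is an eigenvector of every $T(u)$. Call the eigenvalue $\Lambda(u)$. By normality, $\Omega^{\mathsf T}T(u)=\Lambda(u)\Omega^{\mathsf T}$.

Define
$$y(v)=\begin{pmatrix}q^{1/4}\vartheta_1(v)\\ \vartheta_4(v)\end{pmatrix},\qquad Q(v)=\Omega^{\mathsf T}y(v)^{\otimes N}.$$
Both entries of $y(\tau/2)$ are positive, so $Q\not\equiv0$. The function $Q$ is real on the real axis. By (7) and $F\Omega=\Omega$,
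$$Q(-v)=Q(v+i\pi)=\chi Q(v),\qquad Q(v+\tau)=\chi e^{N(v+\tau/2)}Q(v).\tag{19}$$
So $Q$ has $N/2=r+1$ zeros modulo $\tau$ and $i\pi$. One of them is $v_*=(\tau+i\pi)/2$, because (19) gives $Q(v_*)=(-1)^{N/2}\chi Q(v_*)=-Q(v_*)$.

### Step 2. The $TQ$ relation

Let $p=y(\lambda/2)$. Then
$$R(u)\,[p\otimes y(-v)]=h(\lambda-u)\;p\otimes y(v+\lambda).\tag{20}$$
To check this, use Jacobi's identity, in which $x_4=x_1+x_2+x_3$:
$$\prod_{i=1}^4\vartheta_4(x_i)+q\prod_{i=1}^4\vartheta_1(x_i)=\vartheta_4(0)\,\vartheta_4(x_1+x_2)\,\vartheta_4(x_2+x_3)\,\vartheta_4(x_3+x_1).$$
At $(x_1,x_2,x_3)=(\lambda,-u,-\lambda/2)$ this is the $\downarrow\downarrow$ component of (20). Shifting $x_1$, $x_2$ or $x_3$ by $\tau$ gives the $\uparrow\downarrow$, $\downarrow\uparrow$ and $\uparrow\uparrow$ components respectively.

In (20), replace $v$ by $-v$ and apply $\sigma^z\otimes\sigma^z$. Since $\sigma^zy(v)=-y(-v)$, we get
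$$R(\lambda-u)\,[\sigma^zp\otimes y(-v)]=h(u)\;\sigma^zp\otimes y(v-\lambda).$$
The covector $p^\perp=(\sigma^x\sigma^zp)^{\mathsf T}$ annihilates $p$. By (6), the last identity says that for every $e\in\mathbb C^2$,
$$(p^\perp\otimes1)\,R(u)\,[e\otimes y(-v)]=h(u)\,p^\perp(e)\,y(v-\lambda).$$
So in an auxiliary basis starting with $p$, the matrix $R(u)$ applied to $y(-v)$ is triangular. Its diagonal entries are $h(\lambda-u)y(v+\lambda)$ and $h(u)y(v-\lambda)$. Take the trace of the product over all sites and pair with $\Omega$. This gives
$$\chi\,\Lambda(\lambda/2+v)\,Q(v)=D(v)+\chi D(-v),\qquad D(v):=h(\lambda/2-v)^NQ(v+\lambda).\tag{21}$$

Let $\Gamma$ be the circle $\operatorname{Re}v=0$ and $A$ the annulus $-\tau/2<\operatorname{Re}v<0$, both modulo $i\pi$. We will prove the following for all $\lambda\ge\lambda_0$.

> **(P)** $Q$ has $r$ zeros on $\Gamma$, counted with multiplicity, and $\Lambda(\lambda/2+v)$ has no zero on $\Gamma$.

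The zeros of both functions are symmetric under $v\mapsto-\bar v$. So a *simple* zero on $\Gamma$ stays on $\Gamma$ under a small change of $\lambda$.

### Step 3. (P) holds for large $\lambda$

Fix $N$ and let $\lambda\to\infty$. Locally uniformly in $v$, we have $e^{-\lambda}(a,b,c,d)\to(0,0,1,e^{-\ell})$. The limit of $e^{-N\lambda}T$ flips all spins and multiplies by $e^{-j\ell}+e^{-(N-j)\ell}$. Here $j$ is the number of spins that differ from a fixed Néel configuration. On $V$ the number $j$ is odd, so the largest value occurs at $j=1$. Therefore
$$e^{-N(\lambda-\ell/2)}\Lambda(\lambda/2+v)\to2\cosh r\ell .$$
In particular, $\Lambda(\lambda/2+v)$ has no zero on $\Gamma$ for large $\lambda$.

Expand $Q(v)=\sum Q_me^{mv}$ over $m\equiv r\pmod2$. By (19),
$$Q_{-m}=\chi Q_m,\qquad Q_m=\chi e^{-(m-N/2)\tau}Q_{m-N}.$$
Rescale $Q$ so that $\max_{|m|\le r}|Q_m|=1$. By induction, $|Q_m|\le e^{-(|m|-N/2)\tau}$ for $|m|\ge r+2$. So every sequence $\lambda\to\infty$ has a subsequence along which $Q$ converges locally uniformly to a nonzero function $Q_\infty$ with frequencies $|m|\le r$.

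In (21), use (19) to express $Q(\pm v+\lambda)$ through $Q(v\mp\ell)$, and use $h(\lambda/2\pm v)\sim e^{\lambda/2\pm v}$. The limit of (21) is
$$2\cosh(r\ell)\,Q_\infty(v)=Q_\infty(v-\ell)+Q_\infty(v+\ell).$$
Hence $Q_\infty$ is a multiple of $e^{rv}+\chi e^{-rv}$, which has $r$ simple zeros on $\Gamma$. By Hurwitz's theorem and the symmetry of the zeros, (P) holds for large $\lambda$.

### Step 4. (P) holds for all $\lambda\ge\lambda_0$

Suppose only that $Q$ has $r$ zeros on $\Gamma$. Its one remaining zero is then $v_*$. Since $\tau/2<\lambda<\tau$, the only zero of $D$ in $\overline A$ is the simple zero
$$v_1=v_*-\lambda=z_0-\lambda/2\in A.$$

Put $\alpha(v)=\chi D(-v)/D(v)$. By (7) and (19), $\alpha$ has periods $\tau$ and $i\pi$. It is real on the real axis and satisfies $\alpha(-v)=1/\alpha(v)$. Hence $|\alpha|=1$ on $\partial A$.

In $A$, the function $\alpha$ has at most one pole, which is simple and lies at $v_1$. It has a zero of order at least $N$ at $v_0=-\lambda/2$. Let $g\ge0$ be the Green function of $A$, normalized by $g(v,w)\sim-\log|v-w|$. The maximum principle gives
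$$\log|\alpha(v)|\le-Ng(v,v_0)+g(v,v_1)\qquad(v\in A).\tag{22}$$

Both sides of (22) vanish on $\Gamma$. Fix a point of $\Gamma$, and let $\Pi(w)$ be the inward normal derivative of $g(\cdot,w)$ there. Then $\Pi$ is positive and harmonic in $A$. By (22), the outward derivative of $\log|\alpha|$ at that point is at least $N\Pi(v_0)-\Pi(v_1)$.

In the variable $u$, the points $v_0,v_1$ are $0,z_0$, which do not depend on $\lambda$. The annulus is $-\ell/2<\operatorname{Re}u<\lambda/2$, which grows with $\lambda$. So Harnack's inequality gives $\Pi(v_1)\le C_0\Pi(v_0)$, with $C_0$ depending only on $\ell$ and $\lambda_0$.

Take $N>C_0$. Then $\alpha'\ne0$ on $\Gamma$. Since $\chi\Lambda Q=D(1+\alpha)$ and $D\ne0$ on $\Gamma$, *all zeros of $\Lambda Q$ on $\Gamma$ are simple.*

It follows that (P) is an open condition on $\lambda$. It is also closed. Indeed, at a limit point $Q$ still has $r$ zeros on $\Gamma$. A zero of $\Lambda$ on $\Gamma$ would then be simple, so it would persist on $\Gamma$ for nearby $\lambda$, which is a contradiction. By Step 3 and connectedness, (P) holds on all of $[\lambda_0,\infty)$.

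### Step 5. The zeros of $\Lambda$

Set $\lambda=\lambda_0$. For $0\le s<1$, Rouché's theorem shows that $D(1+s\alpha)$ has exactly one zero in $A$. Letting $s\uparrow1$, we see that $\Lambda Q$ has at most one zero in $A$.

On any fixed small circle around $v_1$, (22) gives $|\alpha|<1$ for large $N$. So $\Lambda Q$ has a zero inside this circle. By (P), $Q$ has no zero in $A$, so this is a zero of $\Lambda$.

The annulus $A$ contains the region $0<\operatorname{Re}u<\lambda/2$. By (P), $\Lambda$ has no zero on $\operatorname{Re}u=\lambda/2$. The symmetry $z\mapsto z^*$ now shows that $n=2$ and that the two zeros tend to $z_0$ and $z_0^*$. ∎

This completes the proofs of Proposition 4 and of Theorems 1 and 2.

## 7. Proof of the corollary

As $J_z\downarrow J_x$, we have $1-k=2\omega_x/J$, so $k'\asymp(J_z-J_x)^{1/4}$. Also $K=\log(4/k')+o(1)$ and $K'\to\pi/2$. By (1), $\hat\lambda=\mu/2+O(k'^2)$.

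In (2), it follows that $\zeta$ has a positive limit and that $x_0=\pi K/\hat\lambda\to\infty$. So the term $p=0$ dominates. Since $K\lambda=\pi\hat\lambda/2$, the unrescaled gap satisfies
$$\frac{\pi J}{2K}\,\Delta\asymp e^{-\pi K/\hat\lambda}\asymp (k')^{2\pi/\mu}\asymp(J_z-J_x)^{\pi/(2\mu)}.\qquad∎$$
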